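\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sn}{\mathbb{S}_n}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\kB}{\kappa^{\mathrm{Br}}}
\DeclareMathOperator{\Br}{Br}
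\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\res}{res}
\renewcommand{\thepart}{\Roman{part}}

\title[The $K(n)$-Local Brauer Group]{The $K(n)$-Local Brauer Group at Odd Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Brauer group of the $K(n)$-local stable homotopy category at every height, for all but finitely many primes. It is $\Z/(2p-2)$ if $n=1$ and $p$ is odd, and it is $\Z_p^2\times\Z/(2p^n-2)$ if $n\ge2$, $p\ge5$ and $2p>n^2$. At the other odd primes the same group splits off, and its complement is the group of exotic classes. We construct the generators by letting a procyclic quotient of the Morava stabilizer group act on the category through suspensions. This carries the twisting and $J$-constructions for invertible spectra over to invertible categories.
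\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper computes the group $\Br_n$ of Morita classes of Azumaya algebras in the $K(n)$-local category at an odd prime $p$. The main result, Theorem~\ref{thm:main}, gives an isomorphism
\[
\Br_n\cong\Z_p^2\times\Z/(2p^n-2)
\]
whenever $n\ge2$, $p\ge5$ and $2p>n^2$. At height one it gives $\Br_1\cong\Z/(2p-2)$. A more informative form of the answer, valid for all $n\ge 2$ and all odd $p$, is
\begin{equation}\label{eq:intro}
\Br_n\cong\big[\Z/(2p^n-2)\times\Z_p\big]\times\Z_p\times\kB_n .
\end{equation}
The bracketed factor comes from the Galois group of the residue field, and the next factor from the determinant. The last factor consists of the exotic classes, which occur only at small primes.

An algebra $A$ in a presentably symmetric monoidal $\infty$-category $\cC$ is Azumaya if its category of modules is invertible over $\cC$. The Brauer group is thus the Picard group one categorical level up. For spectra it vanishes, by Antieau and Gepner \cite{AG}. Baker, Richter and Szymik \cite{BRS} introduced the $K(n)$-local version and found nonzero classes, which raised the problem of computing $\Br_n$.

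Let $E$ be the Lubin--Tate spectrum of height $n$ over $\overline{\F}_p$, and let $\G$ be its extended Morava stabilizer group. To compute $\Br_n$ by descent from $E$, there are three things to do:
\begin{enumerate}[(1)]
\item decide which Azumaya algebras are split by $E$;
\item decide which cohomology classes of $\G$ come from Azumaya algebras; and
\item calculate $H^2(\G,E_0^\times)$.
\end{enumerate}

Here is what was known. Hopkins and Lurie \cite{HL} showed that the $K(n)$-local Brauer group of $E$ is nonzero, even though the residue field is algebraically closed. So (1) is not formal. Descent for Brauer groups of ring spectra was developed by Gepner and Lawson \cite{GL}, and was applied to $KO$ and $TMF$ there and in \cite{AMS}. The closest earlier work is that of Mor. He constructed a descent spectral sequence which bounds the subgroup of $\Br_n$ split by a Lubin--Tate spectrum \cite{Mor1}. He also computed the subgroup of $\Br_1$ split by $KU_p$, which is $\Z/(p-1)$ for odd $p$ \cite{Mor2}. By our theorem this subgroup has index two. As for (3), Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} computed $H^1(\G,E_0^\times)$ at all heights. To our knowledge, $\Br_n$ itself has not been determined before for any $n\ge1$ and any $p$.

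Our source of Brauer classes is an idea from the calculation of the exotic $K(2)$-local Picard group by Beaudry, Bobkova, Goerss, Henn, Pham and Stojanoska \cite{BBGHPS}. They let a quotient of the stabilizer group act on a sphere, smash with $E$, and take fixed points. This is their $J$-construction. For a procyclic quotient with generator $\psi$, they also use a twisting construction going back to \cite{GHMR,West}, in which the fiber of $\psi-1$ is replaced by the fiber of $\psi-\alpha$ for a unit $\alpha$. We replace the sphere by the $K(n)$-local category, and the unit by an invertible spectrum. Every surjection $\chi\colon\G\to\Zh$ then gives a homomorphism
\[
J_\chi\colon\Pic_n\longrightarrow\Br_n ,
\]
where $\Pic_n$ is the $K(n)$-local Picard group. As in \cite{BBGHPS}, we detect the resulting classes in a descent filtration. Two choices of $\chi$, applied to the $p$-adically interpolated spheres, produce all of \eqref{eq:intro} other than $\kB_n$. Applied to an exotic invertible spectrum, they show that $\kB_2\ne0$ at $p=3$.

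The upper bound has two parts. First, every Azumaya algebra over the $K(n)$-local sphere is split by $E$, and even by a completed Johnson--Wilson spectrum (Theorem~\ref{thm:split}). The proof uses the action of the Milnor operations on Morava $K$-theory, as in \cite{HL}. Over the Johnson--Wilson spectrum, all obstructions vanish for degree reasons.

Second, we calculate $H^2(\G,E_0^\times)$ at all heights and odd primes (Theorem~\ref{thm:H2}). Following \cite{BSSW}, we pass from Lubin--Tate space to Drinfeld's symmetric space, whose cohomology is known by Colmez, Dospinescu and Nizio\l{} \cite{CDN}. Two new issues arise in degree two. The Brauer group of the Lubin--Tate disc could kill classes during this passage. Also, the group on the Drinfeld side has rank four, and only half of it comes from $\G$. We settle both issues with the Gross--Hopkins period map.

We do not treat $p=2$, and we do not compute $\kB_n$ outside the range in which we show that it vanishes.

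\subsection*{Notation}
The prime $p$ is odd throughout, and cohomology of profinite groups is continuous.
\begin{enumerate}
\item The characters $\nu$ and $\zeta$, the class $\omega$, and the group $\cZ$ are defined in Section~\ref{sec:background}.
\item The spectra $\fp(H)$ and the group $\kB_n$ are defined in Section~\ref{sec:descent}.
\item The homomorphisms $J_\chi$ are defined in Definition~\ref{def:J}.
\item The stack $\cX$ and the classes $\lambda$, $b$ and $c$ are defined in Section~\ref{sec:disc}.
\end{enumerate}

\part{Splitting and Constructing Azumaya Algebras}

\section{The $K(n)$-local category}\label{sec:background}

We fix conventions and recall what we need about Picard groups. Smash products are $K(n)$-localized, and $S$ is the $K(n)$-local sphere. For a $K(n)$-local commutative ring spectrum $F$, we write $\Mod_F$ for the category of $K(n)$-local $F$-modules.

Let $k=\overline{\F}_p$, and let $E$ be the Lubin--Tate spectrum of the Honda formal group of height $n$ over $k$. Write $R=E_0=W(k)[[u_1,\dots,u_{n-1}]]$, with maximal ideal $\fm$. Then
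\[
R^\times=k^\times\times U,\qquad U=1+\fm .
\]
The group $\G=\Sn\rtimes\Gal(k/\F_p)$ acts on $E$. The group $\Sn$ is the semidirect product of a normal pro-$p$ subgroup and a cyclic group $\mu$ of order $p^n-1$. We use two characters,
\[
\nu\colon\G\to\Gal(k/\F_p)=\Zh,\qquad \zeta\colon\G\to\Z_p\subset\Zh .
\]
The first is the projection. The second is trivial on the Galois group, and on $\Sn$ it is the determinant followed by $\Z_p^\times/\F_p^\times\cong\Z_p$. Both $\nu$ and $\nu+\zeta$ map onto $\Zh$.

The extension $S\to E$ is pro-Galois with group $\G$ \cite{DH,Rognes}. Thus $E$ is the colimit of the finite Galois extensions $E^{hN}$, for $N$ open and normal, and these are dualizable. For a closed subgroup $H$, let $E_H^\bullet$ be the Amitsur complex of $E^{hH}\to E$. Then $\pi_tE_H^\bullet$ is the complex of continuous cochains on $H$ with values in $E_t$. Moreover $S\to E$ is descendable in the sense of \cite{Mathew}; see \cite[\S2]{BSSW}.

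Let $\omega\in H^1(\G,R^\times)$ be the class of $E_0S^2$. We use the same letter for its components in $H^1(\G,k^\times)$ and $H^1(\G,U)$. Put
\[
\cZ=\lim_i\Z/p^i(2p^n-2)\cong\Z/(2p^n-2)\times\Z_p .
\]
The group $\Pic_n$ is an extension of $\Z/(2p^n-2)$ by a pro-$p$ group \cite[Proposition 14.3]{HS}. Hence $a\mapsto S^a$ extends from $\Z$ to a homomorphism $\cZ\to\Pic_n$, and the class of $E_0S^{2a}$ is $a\omega$.

\begin{thm}[\cite{BSSW}]\label{thm:BSSW}
If $n\ge2$, then $H^1(\G,U)$ is the free $\Z_p$-module on $\omega$ and the class of the homomorphism $g\mapsto(1+p)^{\zeta(g)}$.
\end{thm}

\begin{defn}
An associative algebra $A$ in $\Mod_F$ is \emph{Azumaya} if it is dualizable, the functor $A\wedge_F-$ is conservative, and $A\wedge_FA^{\mathrm{op}}\to\End_F(A)$ is an equivalence. The Morita classes of Azumaya algebras form a group $\Br(F)$, and $\Br_n=\Br(S)$.
\end{defn}

By \cite[\S2]{HL}, an algebra $A$ is Azumaya exactly when $\Mod_A$ is an invertible presentable $\Mod_F$-linear category. In this way $\Br(F)$ is a subgroup of the group of invertible linear categories.

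\section{Azumaya algebras over Johnson--Wilson theory}\label{sec:split}

In this section $F=E^{h\mu}$, and we show that $\Br(F)=0$. The coefficient ring is
\[
F_*=W(k)[v_1,\dots,v_{n-1},v_n^{\pm1}]^\wedge_I,\qquad I=(v_0,\dots,v_{n-1}),\quad v_0=p .
\]
It is a regular graded local ring, concentrated in degrees divisible by $2p-2$.

Let $K=F/I$, so that $K_*=k[v_n^{\pm1}]$. Since $p$ is odd, $K$ is a commutative ring in the homotopy category of $F$-modules. The ring $\Lambda=\pi_*\End_F(K)$ is the exterior algebra over $K_*$ on derivations $Q_0,\dots,Q_{n-1}$; see \cite[\S\S2, 4]{Strickland}. Their degrees are
\begin{equation}\label{eq:degQ}
|Q_i|=-|v_i|-1\equiv-1\pmod{2p-2}.
\end{equation}
Hence $h(M)=\pi_*(K\wedge_FM)$ defines a conservative symmetric monoidal functor from the homotopy category of $\Mod_F$ to graded $\Lambda$-modules, where the $Q_i$ are primitive. Dimensions below are taken over the graded field $K_*$.

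\begin{lem}\label{lem:matrix}
Let $A$ be an Azumaya $F$-algebra. There is a finite dimensional graded $\Lambda$-module $V$ and a $\Lambda$-linear isomorphism of algebras $h(A)\cong\End_{K_*}(V)$.
\end{lem}

\begin{proof}
The algebra $h(A)$ is nonzero and finite dimensional, and $h(A)\otimes h(A)^{\mathrm{op}}\cong\End_{K_*}(h(A))$. So it is graded simple with graded center $K_*$. By the graded Wedderburn theorem, $h(A)\cong\End_\Delta(V)$ for a graded division algebra $\Delta$. Since $k$ is algebraically closed, $\Delta_0=k$, and therefore $\Delta=k[x^{\pm1}]$.

The even degree elements of $\Delta$ give central elements of $h(A)$, so they lie in $K_*$. In particular $x^2\in K_*$, and so $p^n-1$ divides $|x|$. Thus $|x|$ is even and $\Delta=K_*$.

Graded derivations of a matrix algebra are inner, so $Q_i$ acts as the graded commutator with some $q_i\in\End_{K_*}(V)$ of the same degree. The element $q_iq_j+q_jq_i$ is central, and its degree is congruent to $-2$ modulo $2p-2$. It must therefore vanish. Taking $i=j$ gives $q_i^2=0$. The $q_i$ define the required $\Lambda$-module structure.
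\end{proof}

\begin{thm}\label{thm:split}
The group $\Br(F)$ is zero. In particular, every class in $\Br_n$ is split by $E$.
\end{thm}

\begin{proof}
Let $A$ be Azumaya over $F$. After replacing it by $A\wedge_F\End_F(K)$, we may assume that its underlying $F$-module is a finite sum of suspensions of $K$. The $\Lambda$-module $h(K)$ is free of rank one, and $\pi_*K$ maps isomorphically onto its socle. Hence $h(A)$ is free over $\Lambda$, and $\pi_*A$ is the subalgebra killed by all the $Q_i$. With $V$ as in Lemma~\ref{lem:matrix}, this says
\[
\pi_*A\cong\End_\Lambda(V).
\]
Since $V\otimes V^*$ is free and $V$ is a summand of $V\otimes V^*\otimes V$, the module $V$ is free. Let $r$ be its rank. Then $\pi_*A$ is graded Morita equivalent to $\Lambda$, and it has a simple module $N$ of dimension $r$ corresponding to $K_*$.

We now realize $N$. Toda's obstruction theory (see \cite[Appendix A]{BKS}) produces an $A$-module $Y$ with $\pi_*Y\cong N$, provided that
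\[
\Ext^{s,s-2}_{\pi_*A}(N,N)=0\qquad\text{for all }s\ge3 .
\]
Here the second index is the amount by which a map raises degree. These groups are $\Ext_\Lambda^{s,s-2}(K_*,K_*)$. By \eqref{eq:degQ}, the $s$th term of the Koszul resolution of $K_*$ has its generators in degrees congruent to $-s$ modulo $2p-2$. A map raising degree by $s-2$ sends them to degrees congruent to $-2$, where $K_*$ is zero. So $Y$ exists.

The $F_*$-module $\pi_*Y$ is a sum of $r$ shifts of $K_*$. Thus $Y$ is a nonzero perfect $F$-module, and in particular it is $K(n)$-local and dualizable. The K\"unneth spectral sequence gives
\[
0<\dim h(Y)\le2^nr=\dim V .
\]
But $h(Y)$ is a module over $h(A)=\End_{K_*}(V)$, so it is a shift of $V$. Therefore $A\to\End_F(Y)$ induces an isomorphism on $h$ and is an equivalence. The algebra $\End_F(Y)$ is Morita trivial.
\end{proof}

\section{The descent filtration}\label{sec:descent}

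We next identify $\Br_n$ with a homotopy group of a totalization. The framework is that of \cite{GL,Mor1}. The extra point is that every descent datum comes from an Azumaya algebra.

Write $\pic(F)$ for the Picard spectrum of $\Mod_F$. For a closed subgroup $H\subseteq\G$, put
\[
\fp(H)=\Tot\pic(E_H^\bullet),\qquad\fp_{\le t}(H)=\Tot\tau_{\le t}\pic(E_H^\bullet).
\]
We omit $H$ when $H=\G$. Set $M_0=\Z/2$, $M_1=R^\times$, and $M_t=E_{t-1}$ for $t\ge2$.

\begin{lem}[Compare \cite{Mor1}]\label{lem:layers}
The $i$th homotopy group of the fiber of $\fp_{\le t}(H)\to\fp_{\le t-1}(H)$ is $H^{t-i}(H,M_t)$.
\end{lem}

\begin{proof}
We need $\pi_t\pic(E_H^s)$ to be the group of continuous maps $H^s\to M_t$. This is clear for $t\ge1$. For $t=0$, let $Y$ be an invertible $E_H^s$-module. The ring of locally constant functions $H^s\to E_*/\fm$ is graded absolutely flat. By the K\"unneth formula, $\pi_*(E/\fm\wedge_EY)$ is an invertible module over it. So $H^s$ is the disjoint union of two open sets, over which this module is free on an even and an odd generator, respectively. Over each of them $\pi_*Y$ is pro-free, as in \cite[Proposition 8.4]{HS}. The generator therefore lifts to $\pi_*Y$, and the lift is a basis.
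\end{proof}

We will use a result of Efimov \cite[\S1]{Efimov}. Consider a filtered diagram of dualizable presentable stable categories, whose transition functors have colimit-preserving right adjoints. Then every compact object of the colimit is the image of a compact object at some stage.

\begin{prop}\label{prop:descent}
There are isomorphisms $\Pic_n\cong\pi_0\fp$ and $\Br_n\cong\pi_{-1}\fp$.
\end{prop}

\begin{proof}
Both modules and linear categories descend along descendable maps \cite[\S3]{Mathew}. This gives the first isomorphism. It also identifies $\pi_{-1}\fp$ with the group of invertible $\Mod_S$-linear categories $\cC$ such that $\Mod_E(\cC)\simeq\Mod_E$, linearly over $E$. By Theorem~\ref{thm:split}, this group contains $\Br_n$. It remains to show that every such $\cC$ is a category of modules.

The category $\Mod_S$ is a symmetric monoidal localization of $\Sp$. So tensor products of its module categories may be formed over $\Sp$, and colimit-preserving functors between them are automatically linear. The monochromatic layer is a colimit-preserving functor $\Mod_S\to\Sp$ which is a section of $K(n)$-localization. The two composites
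\[
\Sp\to\Mod_S\simeq\cC\otimes\cC^{-1},\qquad\cC^{-1}\otimes\cC\simeq\Mod_S\to\Sp
\]
thus show that $\cC$ is dualizable over $\Sp$. The same then holds for $\Mod_{E^{hN}}(\cC)=\cC\otimes\Mod_{E^{hN}}$.

The colimit of these categories, over open normal subgroups $N$, is $\Mod_E(\cC)\simeq\Mod_E$. It has the compact generator $E/\fm$. By Efimov's result, this generator comes from a compact object of some $\Mod_{E^{hN}}(\cC)$. Let $X$ be the underlying object of $\cC$. It is compact, because $E^{hN}$ is dualizable. Since $E\wedge E^{hN}$ is a finite product of copies of $E$, the object $E\wedge X$ has $E/\fm$ as a retract.

Suppose $\Hom(X,Y)=0$. Then
\[
\Hom_E(E\wedge X,E\wedge Y)\simeq E\wedge\Hom(X,Y)=0 .
\]
So $E\wedge Y=0$, and $Y=0$ by descendability. Hence $X$ is a compact generator, and $\cC$ is the category of modules over $\End(X)$. This algebra is Azumaya because $\cC$ is invertible.
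\end{proof}

The generator of $\pi_0\fp_{\le0}=\Z/2$ lifts to $S^1\in\Pic_n$. Lemma~\ref{lem:layers} therefore gives an exact sequence
\begin{equation}\label{eq:alg}
0\to H^2(\G,R^\times)\to\pi_{-1}\fp_{\le1}\to H^1(\G,\Z/2).
\end{equation}

\begin{defn}
Let $\varepsilon\colon\Br_n\to\pi_{-1}\fp_{\le1}$ be the truncation map. Its kernel $\kB_n$ is the \emph{exotic Brauer group}. The image of a Brauer class in $H^1(\G,\Z/2)$ is its \emph{parity}.
\end{defn}

\begin{lem}\label{lem:parity}
The parity of a Brauer class is either $0$ or the reduction of $\nu$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:split}, the class restricts to zero in $\pi_{-1}\fp(\mu)$. So its parity vanishes on $\mu$. Since $p$ is odd, it vanishes on all of $\Sn$.
\end{proof}

\begin{lem}\label{lem:sparse}
If $2p>n^2$ and $(n,p)\ne(2,3)$, then $\kB_n=0$.
\end{lem}

\begin{proof}
The hypotheses imply that $p-1$ does not divide $n$, so $H^s(\G,E_*)=0$ for $s>n^2$. Also $H^*(\G,E_m)=0$ unless $2p-2$ divides $m$; see \cite[\S1]{CZ} for both facts. The groups which contribute to $\pi_{-1}$ of the fiber of $\fp\to\fp_{\le1}$ are $H^{t+1}(\G,E_{t-1})$ with $t\ge2$. Such a group can be nonzero only if $2p\le t+1\le n^2$. The horizontal vanishing line ensures convergence.
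\end{proof}

\section{The $J$-construction for Brauer groups}\label{sec:J}

We now adapt the constructions of \cite[\S\S4--5]{BBGHPS}. Let $\chi\colon\G\to\Zh$ be a continuous surjection with kernel $H$, and choose $\psi\in\G$ with $\chi(\psi)=1$. Then $\psi$ acts on the extension $E^{hH}\to E$, and hence on $E_H^\bullet$. The maps
\[
\res,\ \psi\circ\res\colon E_\G^\bullet\longrightarrow E_H^\bullet
\]
are determined by two $S$-algebra maps $E\to E$, so there is a canonical cosimplicial homotopy between them.

\begin{prop}\label{prop:fiber}
This homotopy gives a fiber sequence
\[
\fp\xrightarrow{\ \res\ }\fp(H)\xrightarrow{\ \psi-1\ }\fp(H),
\]
and compatible fiber sequences for all the $\fp_{\le t}$.
\end{prop}

\begin{proof}
Since $\fp(H)=\lim_t\fp_{\le t}(H)$, it suffices to treat the layers of Lemma~\ref{lem:layers}. On cochains, the homotopy is the usual one for conjugation by $\psi$. So we must show that restriction along $H\rtimes\Z\to H\rtimes\Zh=\G$ is an isomorphism on cohomology with coefficients in $M_t$.

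The groups $\Z$ and $\Zh$ have the same cohomology with coefficients in a discrete torsion $\Zh$-module. By the Hochschild--Serre spectral sequence, the claim holds for every discrete torsion $\G$-module. Each $M_t$ is the limit of a tower of surjections of such modules, obtained by reducing modulo the powers of $\fm$. The claim follows by passing to the limit.
\end{proof}

\begin{defn}\label{def:J}
The homomorphism $J_\chi$ is the composite
\[
\Pic_n=\pi_0\fp\xrightarrow{\ \res\ }\pi_0\fp(H)\xrightarrow{\ \partial\ }\pi_{-1}\fp=\Br_n .
\]
We also put $J_\zeta=J_{\nu+\zeta}-J_\nu$.
\end{defn}

\begin{rem}
The descent datum for $J_\chi(P)$ is the category $\Mod_{E^{hH}}$, with the usual action of $\psi$ composed with $P\wedge-$. Proposition~\ref{prop:fiber} shows that this action of $\Z$ determines a continuous descent datum. Proposition~\ref{prop:descent} then provides an Azumaya algebra which represents it.
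\end{rem}

We say that $x\in H^{t-i}(\G,M_t)$ \emph{detects} an element of $\pi_i\fp$ if they have the same image in $\pi_i\fp_{\le t}$.

\begin{prop}\label{prop:detect}
If $P\in\Pic_n$ is detected by $x\in H^t(\G,M_t)$, then $J_\chi(P)$ is detected by $\pm\chi\cup x\in H^{t+1}(\G,M_t)$. The sign depends only on $t$. The same formula holds for $J_\zeta$.
\end{prop}

\begin{proof}
The fiber sequences of Proposition~\ref{prop:fiber} are compatible with truncation. On the $t$th layer, $\partial\circ\res$ is restriction to $H$ followed by the boundary map of the Wang sequence. This is cup product with $\chi$, up to sign. The formula for $J_\zeta$ follows by subtraction.
\end{proof}

\part{Cohomology of the Units and the Calculation of $\Br_n$}

It remains to calculate $H^2(\G,R^\times)$. Nearly all of the work concerns $H^2(\G,U)$, and we assume $n\ge2$ until Theorem~\ref{thm:H2}.

\section{The Lubin--Tate disc}\label{sec:disc}

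In this section we embed $H^2(\G,U)$ in the cohomology of a $p$-adic analytic stack, and we find a constraint on its image.

Let $L=W(\F_{p^n})[1/p]$, and let $C$ be a completed algebraic closure of $L$. Put $\G_0=\Sn\rtimes\Gal(L/\Q_p)$. Let $R_0$ be the Lubin--Tate ring over $\F_{p^n}$, with principal units $U_0$. Inflation gives
\[
H^*(\G_0,U_0)\cong H^*(\G,U),
\]
as one sees by applying the additive form of Hilbert's Theorem 90 to the quotients $\fm^i/\fm^{i+1}$. The rigid generic fiber $\cD$ of $R_0$ is an open polydisc over $L$ of dimension $n-1$. Let
\[
\cX=[\cD/\G_0]
\]
be the quotient stack, formed in diamonds. It is also the quotient of the generic fiber of $R$ by $\G$.

Cohomology of rigid spaces and stacks is pro-\'etale. It carries its natural condensed structure, so a torsor under a profinite group has a Hochschild--Serre spectral sequence; see \cite{BSSWrat,BSSW}. We write $(f)$ for the Kummer class of a unit $f$. The Kummer sequence gives an $H^*(\G,\Z_p)$-linear map
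\[
j\colon H^s(\G,U)\longrightarrow H^{s+1}(\cX,\Z_p(1)),
\]
and we put $c=j(\omega)$.

Local class field theory gives $H^0(\Q_p,\Z_p(1))=0$ and
\begin{equation}\label{eq:lcft}
\begin{gathered}
H^1(\Q_p,\Z_p)=\Z_p\{\nu,\lambda\},\\
H^1(\Q_p,\Z_p(1))=\Z_p\{(p),(1+p)\},\qquad H^2(\Q_p,\Z_p(1))=\Z_p\{b\}.
\end{gathered}
\end{equation}
There is no cohomology above degree two. Here $\lambda$ classifies the cyclotomic $\Z_p$-extension, and $\nu$ the unramified one. We normalize $\nu$ to agree on $\cX$ with the $p$-part of the character $\nu$ of $\G$.

\begin{lem}\label{lem:disc}
Let $\cB=H^2(\cD,\Z_p(1))$.
\begin{enumerate}
\item We have $H^0(\cD,\Z_p(1))=0$ and $H^1(\cD,\Z_p(1))=\Z_p\{(p)\}\times U_0$.
\item There is an $\Sn$-equivariant exact sequence
\[
0\to H^2(L,\Z_p(1))\to\cB\xrightarrow{\ \rho\ }\Omega^1(\cD)
\]
such that $\rho((f)\cup\lambda)=\dlog f$ for $f\in U_0$.
\end{enumerate}
\end{lem}

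\begin{proof}
Exhaust $\cD$ by the closed polydiscs $\cD_i$ of radius $|p|^{1/i}$, with $i$ prime to $p$. They are geometrically connected, so $H^0(\cD_i,\Z_p(1))=0$. After an extension of degree $i$, the space $\cD_i$ becomes a closed unit polydisc. Hence its Picard group is killed by $i$. Its group of units is $p^\Z\times\F_{p^n}^\times\times U_i$, where $U_i$ is the $p$-complete group of functions with $\|f-1\|<1$. Kummer theory now shows that
\[
H^1(\cD_i,\Z_p(1))=\Z_p\{(p)\}\times U_i ,
\]
and that this group maps onto $H^1(\cD_i,\Z/p(1))$. Thus $H^2(\cD_i,\Z_p(1))$ is torsion free.

Since $L$ is locally compact, $U_{i'}$ has relatively compact image in $U_i$ for $i'>i$. The tower $(U_i)$ is therefore pro-isomorphic to a tower of compact groups, and $\lim^1U_i=0$. Also $\lim U_i=U_0$. This proves (1), and shows that $\cB=\lim H^2(\cD_i,\Z_p(1))$. The latter group injects into $\lim H^2(\cD_i,\Q_p(1))$. Hence $\cB\to H^2(\cD,\Q_p(1))$ is injective.

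By Colmez and Nizio\l{} \cite{CN}, for $r\ge1$ there are isomorphisms of topological Galois modules
\[
H^r(\cD_C,\Q_p(r))\cong\Omega^r(\cD_C)^{d=0}.
\]
For $r=1$ we use the natural isomorphism given by Kummer theory and $\dlog$ on the $\cD_{i,C}$. Its inverse integrates a form and exponentiates a small multiple of the primitive.

Now descend from $C$ to $L$. Tate's theorem \cite{Tate} gives
\[
H^0\big(L,\Omega^2(\cD_C)^{d=0}(-1)\big)=0,\qquad H^1\big(L,\Omega^1(\cD_C)^{d=0}\big)=\Omega^1(\cD)^{d=0}\cdot\lambda .
\]
We obtain a natural map $\rho\colon H^2(\cD,\Q_p(1))\to\Omega^1(\cD)$, whose kernel is the image of $H^2(L,\Q_p(1))$. With the appropriate sign it satisfies the stated formula. Finally, the origin of $\cD$ splits $H^2(L,\Z_p(1))$ off from $\cB$, and by the previous paragraph $\rho$ is injective on the complement.
\end{proof}

\begin{lem}\label{lem:GH}
Let $g\mapsto\omega_g\in U_0$ be a cocycle representing $\omega$.
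\begin{enumerate}
\item There is no nonzero $\Sn$-invariant element of $\Omega^1(\cD)$.
\item There is no $\theta\in\Omega^1(\cD)$ with $g\theta-\theta=\dlog\omega_g$ for all $g\in\Sn$.
\end{enumerate}
\end{lem}

\begin{proof}
The period map of Gross and Hopkins \cite{GH} is an \'etale $\Sn$-equivariant map $\cD\to\mathbb{P}^{n-1}_L$. It pulls $\cO(1)$ back to the Lie algebra of the universal deformation, an equivariant line bundle with class $\pm\omega$. The action on projective space is linear, and the Lie algebra of $\Sn$ spans $\mathfrak{gl}_n(L)$ over $L$.

A form as in (2) defines an invariant connection on this line bundle. Over $C$, the period map identifies a small polydisc around any classical point with a polydisc around a point $x\in\mathbb{P}^{n-1}$. Differentiating the action of $\Sn$, we get a form or a connection near $x$ which is invariant under $\mathfrak{gl}_n(C)$. Let $\mathfrak{q}$ be the stabilizer of $x$ in this Lie algebra.

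Some element of $\mathfrak{q}$ acts by a nonzero scalar on the cotangent space at $x$. So an invariant form vanishes at $x$, which proves (1).

Suppose $\nabla$ is an invariant connection on $\cO(1)$ near $x$. For $\eta\in\mathfrak{gl}_n(C)$, the action of $\eta$ on sections differs from $\nabla_\eta$ by a function $m(\eta)$. Invariance gives $\xi(m(\eta))=m([\xi,\eta])$. So $m([\xi,\eta])$ vanishes at $x$ whenever $\xi\in\mathfrak{q}$. Take $\xi$ to be a root vector in the nilradical of $\mathfrak{q}$, and $\eta$ the opposite root vector. Then $[\xi,\eta]$ lies in $\mathfrak{q}$ and acts by a nonzero scalar on the fiber of $\cO(1)$ at $x$. That scalar is the value of $m([\xi,\eta])$ at $x$, a contradiction.
\end{proof}

\begin{prop}\label{prop:LT}
The following hold.
\begin{enumerate}
\item The map $j\colon H^2(\G,U)\to H^3(\cX,\Z_p(1))$ is injective.
\item The $\Z_p$-module $H^2(\cX,\Z_p(1))$ is free on $c$, $\zeta\cup(1+p)$, $\zeta\cup(p)$ and $b$.
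\item Let $\gamma,\delta\in\Z_p$. If $\gamma\,\lambda c+\delta\,\zeta b$ is in the image of $j$, then $\gamma=\delta=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the spectral sequence
\[
E_2^{s,t}=H^s(\G_0,H^t(\cD,\Z_p(1)))\Longrightarrow H^{s+t}(\cX,\Z_p(1)).
\]
The row $t=0$ vanishes. The next row is $H^*(\G_0,\Z_p)\times H^*(\G,U)$, and on the second factor its edge map is $j$. By Lemmas~\ref{lem:disc} and \ref{lem:GH},
\[
E_2^{0,2}=H^2(L,\Z_p(1))\cong\Z_p .
\]

We compute $d_2$ on this group by comparison with the spectral sequence of $L/\Q_p$. The principal units of $L$ have no higher cohomology over $\Gal(L/\Q_p)$, since the extension is unramified. So $d_2$ takes values in $H^2(\Gal(L/\Q_p),\Z_p)$, which is a direct summand of $H^2(\G_0,\Z_p)$. Its image thus meets $H^2(\G,U)$ trivially, proving (1).

The comparison also shows that the kernel of this $d_2$ is generated by the image of $b$, which is nonzero. We have $H^1(\G_0,\Z_p)=\Z_p\{\zeta\}$, so (2) follows from Theorem~\ref{thm:BSSW}.

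In (3), the class has filtration at least two, so it maps to zero in $E_\infty^{1,2}\subseteq H^1(\G_0,\cB)$. This means that there is an element $z\in\cB$ such that
\[
\pm\gamma\,(\omega_g)\cup\lambda\pm\delta\,\zeta(g)\,b=gz-z\qquad\text{for all }g\in\Sn ,
\]
with signs independent of $g$. Apply $\rho$. Lemma~\ref{lem:GH}(2) forces $\gamma=0$. Then $\rho(z)$ is invariant, hence zero. So $z$ lies in $H^2(L,\Z_p(1))$ and is fixed by $\Sn$. It follows that $\delta=0$.
\end{proof}

\section{Drinfeld's space and the cohomology of the units}\label{sec:drinfeld}

We now calculate $H^3(\cX,\Z_p(1))$ from a second presentation of $\cX$. Let $\cH\subset\mathbb{P}^{n-1}_{\Q_p}$ be the complement of the rational hyperplanes. Put
\[
\Gamma=\GL_n(\Z_p),\qquad\Pi=\Gal(\overline{\Q}_p/\Q_p)\times\Gamma .
\]
The isomorphism between the Lubin--Tate and Drinfeld towers, due to Faltings and to Scholze and Weinstein \cite{SW}, gives an isomorphism of stacks over $\Q_p$
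\begin{equation}\label{eq:towers}
\cX\cong[\cH/\Gamma]=[\cH_C/\Pi].
\end{equation}
It is stated in this form in \cite[\S1.2]{BSSW}.

Let $\cM$ be the profinite module of $\Z_p$-valued measures on the set of rational hyperplanes. Let $\cM_0$ be the submodule of measures of total mass zero.

\begin{thm}[\cite{CDN}]\label{thm:CDN}
For $1\le t\le n-1$, the topological $\Pi$-module $H^t(\cH_C,\Z_p(t))$ is the dual of a generalized Steinberg representation. In particular it has trivial Galois action, and it is a closed submodule of the $\Z_p$-valued measures on a partial flag variety of $\Q_p^n$ of positive dimension. For $t\ge n$ it is zero. For $t=1$ it is $\cM_0$, and for linear forms $\ell,\ell'$ the Kummer class $(\ell/\ell')$ corresponds to the difference of the Dirac measures at their kernels.
\end{thm}

At height two we will also need to keep track of the constants in this description. Let $\Theta=1+p\Z_p$, and write $\langle a\rangle\in\Theta$ for the projection of $a\in\Z_p^\times$. Take the sum of $\Theta$ and the free profinite $\Z_p$-module on the space of primitive linear forms $\ell$ on $\Z_p^n$. Let $\cN$ be its quotient by the closure of the relations $[a\ell]=[\ell]+\langle a\rangle$. This gives an extension of $\Gamma$-modules
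\begin{equation}\label{eq:N}
0\to\Theta\to\cN\to\cM\to0 .
\end{equation}

\begin{lem}\label{lem:GL}
The following hold.
\begin{enumerate}
\item $H^1(\Gamma,\Z_p)\cong\Z_p$ and $H^2(\Gamma,\Z_p)=0$.
\item $H^s(\Gamma,\cM)=0$ for $s\le n-1$.
\item If $n=2$, the boundary map $H^2(\Gamma,\cM)\to H^3(\Gamma,\Theta)\otimes\Q$ of \eqref{eq:N} is injective.
\end{enumerate}
\end{lem}

\begin{proof}
We use the results of Lazard \cite{Lazard} on compact $p$-adic Lie groups. The abelianization of $\Gamma$ is $\Z_p^\times$, which has no $p$-torsion. So $H^1(\Gamma,\Z_p)\cong\Z_p$, and $H^2(\Gamma,\Z_p)$ is torsion free. The latter group is finite because $H^2(\mathfrak{gl}_n,\Q_p)=0$. This proves (1).

Let $\Gamma'$ be the first congruence subgroup. It is an orientable Poincar\'e duality group of dimension $n^2$, and $\Gamma$ preserves its orientation. Write $\cM=\Z_p[[\Gamma/B]]$, where $B$ is the stabilizer of a hyperplane, and put $B'=B\cap\Gamma'$. Duality and Shapiro's lemma give
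\begin{equation}\label{eq:shapiro}
H^s(\Gamma',\cM)\cong H_{n^2-s}(\Gamma',\cM)\cong\mathrm{Ind}_{B/B'}^{\Gamma/\Gamma'}H_{n^2-s}(B',\Z_p).
\end{equation}
The group $B'$ is a Poincar\'e duality group of dimension $n^2-n+1$. Its adjoint representation has nontrivial determinant, so its top homology with coefficients in $\Z_p$ vanishes. Hence \eqref{eq:shapiro} is zero for $s\le n-1$. The Hochschild--Serre spectral sequence gives (2).

Let $n=2$. The same spectral sequence gives $H^2(\Gamma,\cM)=H_2(B',\Z_p)^{B/B'}$. Write $B'=T'\ltimes N'$, with $T'\cong\Z_p^2$ diagonal and $N'\cong\Z_p$ unipotent. Then
\[
H_2(B',\Z_p)=H_2(T',\Z_p)\oplus H_1(T',N').
\]
The matrix $\mathrm{diag}(1,-1)$ acts by $-1$ on the second summand. So $H^2(\Gamma,\cM)$ embeds in $H_2(T',\Z_p)\cong\Z_p$, and it suffices to show that the boundary map is rationally nonzero.

Let $\tau\colon B\to\Theta$ be the projection of the character by which $B$ scales an equation of its hyperplane. Under Shapiro's lemma, $\tau$ is the class of \eqref{eq:N}. Duality therefore identifies the rational boundary map, up to a nonzero scalar, with
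\[
H_2(B,\Z_p)\otimes\Q\xrightarrow{\ \tau\cap-\ }H_1(B,\Theta)\otimes\Q\longrightarrow H_1(\Gamma,\Theta)\otimes\Q .
\]
The first map sends the fundamental class of $T'$ to that of $T'\cap\ker\tau$, up to a unit. This subgroup is one of the two diagonal factors. The determinant is injective on it, so its class has nonzero image under the second map.
\end{proof}

\begin{prop}\label{prop:H3}
The $\Z_p$-module $H^3(\cX,\Z_p(1))$ is free on $\nu c$, $\zeta c$, $\lambda c$ and $\zeta b$.
\end{prop}

\begin{proof}
By \eqref{eq:towers} there is a spectral sequence of $H^*(\Pi,\Z_p)$-modules
\[
E_2^{s,t}=H^s(\Pi,H^t(\cH_C,\Z_p(1)))\Longrightarrow H^{s+t}(\cX,\Z_p(1)).
\]
We go through its terms of low degree.

\emph{The vanishing terms.} A flag variety of positive dimension carries no nonzero $\Gamma$-invariant $\Z_p$-valued measure, since the mass of each residue disc would be divisible by every power of $p$. So $H^t(\cH_C,\Z_p)^\Gamma=0$ for $t\ge1$, and $E_2^{0,t}=0$ for these $t$. It follows that $E_2^{1,2}$ consists of the Galois invariants in $H^1(\Gamma,H^2(\cH_C,\Z_p(2)))(-1)$. A Galois element with cyclotomic character $-1$ acts by $-1$ on this group. Hence $E_2^{1,2}=0$.

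\emph{The characters.} The same vanishing of invariants gives $H^1(\cX,\Z_p)=H^1(\Pi,\Z_p)$. By \eqref{eq:lcft} and Lemma~\ref{lem:GL}, this module is free of rank three. The connected space $\cD_C$ is a torsor over $\cX$ under $\Sn\rtimes\Gal(\overline{\Q}_p/\Q_p)$, and $(\nu,\zeta,\lambda)$ maps this group onto $\Z_p^3$. So $\nu$, $\zeta$ and $\lambda$ are linearly independent in $H^1(\cX,\F_p)$. They therefore form a basis of $H^1(\Pi,\Z_p)$.

\emph{The row $t=0$.} Apply the K\"unneth formula, using \eqref{eq:lcft} and Lemma~\ref{lem:GL}(1). We find that $E_2^{2,0}$ has rank three, and that $E_2^{3,0}=H^1(\Pi,\Z_p)\cdot b$ is free of rank one. Since $\nu b=\lambda b=0$, the latter is generated by $\zeta b$.

\emph{The row $t=1$.} Lemma~\ref{lem:GL}(2) gives $H^0(\Pi,\cM)=H^1(\Pi,\cM)=0$, and shows that inflation $H^2(\Gamma,\cM)\to H^2(\Pi,\cM)$ is an isomorphism. From $0\to\cM_0\to\cM\to\Z_p\to0$ we get $E_2^{1,1}=\Z_p\{e\}$, where $e$ is the extension class. We also get an exact sequence
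\begin{equation}\label{eq:row1}
0\to H^1(\Pi,\Z_p)\xrightarrow{\ e\ }E_2^{2,1}\to H^2(\Gamma,\cM).
\end{equation}

By Proposition~\ref{prop:LT}(2), the abutment has rank four in degree two. So $d_2\colon E_2^{1,1}\to E_2^{3,0}$ is not injective. As a map $\Z_p\to\Z_p$, it must be zero. Thus $H^2(\cX,\Z_p(1))$ maps onto $E_2^{1,1}$. Its basis elements other than $c$ come from $\Pi$, so $c$ is detected by a unit multiple of $e$.

We conclude that $\zeta b$ is a basis of $E_\infty^{3,0}$, and that $\nu c$, $\zeta c$, $\lambda c$ are detected by a basis of the first term of \eqref{eq:row1}. It remains to show that every $d_2$-cycle $y\in E_2^{2,1}$ has image $\bar y=0$ in $H^2(\Gamma,\cM)$. For $n\ge3$, that group vanishes by Lemma~\ref{lem:GL}(2).

\emph{Height two.} Let $\cN_0\subset\cN$ be the preimage of $\cM_0$. The assignments $a\mapsto(a)$ and $[\ell]-[\ell']\mapsto(\ell/\ell')$ define a continuous $\Gamma$-map $\cN_0\to H^1(\cH,\Z_p(1))$. Indeed, on each affinoid the class of $\ell/\ell'$ modulo $p^m$th powers is locally constant in $(\ell,\ell')$. Since $H^0(\cH,\Z_p(1))=0$, we obtain a $\Pi$-equivariant map
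\[
\cN_0[-1]\longrightarrow R\Gamma(\cH,\Z_p(1))\longrightarrow R\Gamma(\cH_C,\Z_p(1)).
\]
On $H^1$ it induces the projection $\cN_0\to\cM_0$. On $\Theta[-1]$ it factors through the Kummer map $\Theta[-1]\to\Z_p(1)$. Thus, up to sign, $d_2(y)$ is the image of $\bar y$ under
\[
H^2(\Gamma,\cM)\longrightarrow H^3(\Gamma,\Theta)\longrightarrow H^4(\Pi,\Z_p(1)).
\]
The first map is the boundary map of \eqref{eq:N}. The second is the external product with the Kummer class $(1+p)$, which is rationally injective by the K\"unneth formula. By Lemma~\ref{lem:GL}(3), the composite is injective. So $d_2(y)=0$ implies $\bar y=0$.
\end{proof}

\begin{thm}\label{thm:H2}
Let $p$ be odd and $n\ge1$.
\begin{enumerate}
\item The group $H^2(\G,k^\times)$ is cyclic of order $p^n-1$, generated by $\nu\cup\omega$.
\item If $n\ge2$, then $H^2(\G,U)$ is the free $\Z_p$-module on $\nu\cup\omega$ and $\zeta\cup\omega$.
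\item If $n=1$, then $H^2(\G,U)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
The module $k^\times$ is prime-to-$p$ torsion, so in (1) we may replace $\G$ by $\mu\rtimes\Zh$. We have $H^2(\mu,k^\times)=0$. The group $H^1(\mu,k^\times)$ is cyclic of order $p^n-1$, generated by the Galois invariant class $\omega$. Hence $H^2(\G,k^\times)=H^1(\Zh,H^1(\mu,k^\times))$ is as stated.

For (2), the map $j$ sends $\nu\cup\omega$ and $\zeta\cup\omega$ to $\pm\nu c$ and $\pm\zeta c$. By Proposition~\ref{prop:H3} these are linearly independent. By the same result and Proposition~\ref{prop:LT}(3), they span the image of $j$. Now apply Proposition~\ref{prop:LT}(1).

In (3), the group is $H^2(\Z_p^\times,1+p\Z_p)$, which vanishes.
\end{proof}

\section{The group $\Br_n$}\label{sec:main}

We now put the pieces together. Regard $\Z_p$ as the pro-$p$ factor of $\cZ$, and define
\[
J\colon\cZ\times\Z_p\longrightarrow\Br_n,\qquad J(a,a')=J_\nu(S^a)+J_\zeta(S^{a'}).
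\]

\begin{thm}\label{thm:main}
Let $p$ be an odd prime.
\begin{enumerate}
\item If $n\ge2$, then $J$ and the inclusion of $\kB_n$ define an isomorphism
\[
\cZ\times\Z_p\times\kB_n\cong\Br_n .
\]
\item If $n\ge2$, $p\ge5$ and $2p>n^2$, then $J$ is an isomorphism, and so
\[
\Br_n\cong\Z_p^2\times\Z/(2p^n-2).
\]
\item If $n=1$, then $J$ restricts to an isomorphism from the torsion subgroup $\Z/(2p-2)$ of $\cZ$ onto $\Br_1$.
\end{enumerate}
\end{thm}

\begin{proof}
The element $a'$ is always divisible by two. By Proposition~\ref{prop:detect} with $t=0$, the parity of $J(a,a')$ is $a\nu$ modulo $2$. By the same result with $t=1$,
\[
\varepsilon J(2a,2a')=\pm(a\,\nu\cup\omega+a'\,\zeta\cup\omega)\in H^2(\G,R^\times).
\]
Let $n\ge2$. We have $2\cZ\cong\Z/(p^n-1)\times\Z_p$. So Theorem~\ref{thm:H2} shows that $\varepsilon J$ maps $2\cZ\times\Z_p$ isomorphically onto $H^2(\G,R^\times)$. By \eqref{eq:alg} and Lemma~\ref{lem:parity}, the map $\varepsilon J$ is then an isomorphism from $\cZ\times\Z_p$ onto the image of $\varepsilon$. This proves (1), and (2) follows from Lemma~\ref{lem:sparse}.

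For $n=1$, Theorem~\ref{thm:H2} gives $H^2(\G,R^\times)=\Z/(p-1)$, generated by $\nu\cup\omega$. The same argument applies with the torsion subgroup of $\cZ$ in place of $\cZ\times\Z_p$, and $\kB_1=0$ by Lemma~\ref{lem:sparse}.
\end{proof}

Finally, we use the $J$-construction to show that the prime $3$ must be excluded from part (2).

\begin{prop}
If $p=3$, then $\kB_2\ne0$.
\end{prop}

\begin{proof}
By \cite{GHMR}, there is an exotic invertible $K(2)$-local spectrum $P$ detected by a class $x\in H^5(\G,E_4)$ whose restriction to a subgroup $C_3\subset\mathbb{S}_2$ of order three is nonzero. (For the comparison between their invariant and the filtration used here, see \cite[\S1.3]{CZ}.) By Proposition~\ref{prop:detect}, the class $J_\zeta(P)$ is exotic and is detected by $\pm\zeta\cup x\in H^6(\G,E_4)$.

Let $Z=1+3\Z_3$, a central subgroup on which $\zeta$ is an isomorphism onto $\Z_3$. It acts on $E_4$ by scalars congruent to $1$ modulo $3$. So it acts trivially on $H^5(C_3,E_4)$, which is killed by $3$. The Wang sequence of $C_3\times Z$ now shows that $\zeta\cup x\ne0$.

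By sparseness, $\fp_{\le4}\simeq\fp_{\le1}$. The group $\pi_0\fp_{\le1}$ is the algebraic Picard group, and $\Pic_2$ maps onto it \cite{BSSW}. Therefore the boundary map $\pi_0\fp_{\le4}\to H^6(\G,E_4)$ is zero, and $H^6(\G,E_4)$ injects into $\pi_{-1}\fp_{\le5}$. Hence $J_\zeta(P)\ne0$.
\end{proof}

\end{document}
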